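\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Boundary quotients and the conformal Martin boundary]{Boundary quotients for $p$-Laplace-type equations with measurable coefficients, and the conformal Martin boundary: a threshold at $p=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

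\begin{abstract}
We study the quotient of two positive solutions of a $p$-Laplace-type equation with bounded measurable coefficients, near a part of the boundary where both vanish. For $p>2$ and $n\le p\le4$ we prove that the quotient is H\"older continuous up to the boundary of every uniform domain in $\R^n$ with uniformly $p$-thick complement. For $p>4$ and $n\ge3$ we show that it can be discontinuous, even in a half-space. In the conformal case $p=n\ge3$ it follows that Martin kernel functions are unique for every bounded measurable conformal structure if and only if $n\le4$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rate at which positive solutions of
\begin{equation}\label{eq:main}
\dv\A(x,\nabla u)=0
\end{equation}
vanish at the boundary of a uniform domain $\Om\subset\R^n$. Here $\A$ is of $p$-Laplace type and is merely measurable in $x$. The model is
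\begin{equation}\label{eq:model}
\A(x,X)=(\mathsf M(x)X\cdot X)^{(p-2)/2}\,\mathsf M(x)X
\end{equation}
with $\mathsf M$ symmetric, bounded and uniformly positive definite. If $\det\mathsf M=1$, this is the $p$-Laplacian of a Riemannian metric biLipschitz equivalent to the Euclidean one.

Kline, Li and Shanmugalingam~\cite{KLS} treat a reflected fractional $p$-Laplace-type problem as a local problem on a uniform domain, and prove that continuous boundary data are attained. Their domain is a hyperbolic filling, which depends on choices. One would like to know how much of the finer boundary theory of a uniform domain survives a biLipschitz change of its geometry. For linear equations the central results do survive. The quotient of two positive solutions vanishing on a part of the boundary is H\"older continuous there, and the Martin boundary is the topological boundary; see~\cite{CFMS,JK,Ai}.

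For $p\ne2$, Lewis and Nystr\"om~\cite{LN} proved H\"older continuity of quotients for the $p$-Laplacian in Lipschitz domains, and solved the Martin boundary problem in $C^1$ and convex domains. Operators with H\"older continuous coefficients in Reifenberg flat domains are treated in~\cite{LLN}. These proofs rest on a pointwise lower bound for the gradient near the boundary, which is not available for measurable coefficients or in general uniform domains. Recently Hara~\cite{Ha} proved that the quotient is \emph{bounded} in every uniform domain. His theorem covers the larger class of homogeneous monotone operators with admissible weights, and he gives an example in that class in which the quotient has no boundary limit. The conformal Martin boundary, which is the case $p=n$, was introduced by Holopainen, Shanmugalingam and Tyson~\cite{HST} and studied further in~\cite{Sh,AS}; see~\cite{BV} for smooth domains. To our knowledge it has not been identified for general uniform domains when $n\ge3$.

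We determine, for $n\ge 3$ and $p\ge n$, exactly when the linear theory carries over to~\eqref{eq:main}. The terminology is fixed in Section~\ref{sec:prelim}. The thickness hypothesis below is automatic when $p>n$, and it holds in every NTA domain.

\begin{thm}\label{thm:A}
Let $n\ge2$, $p>2$ and $n\le p\le4$. Let $\A$ satisfy~\eqref{eq:struct}, and let $\Om\subset\R^n$ be a uniform domain with uniformly $p$-thick complement. There are constants $C,L\ge1$ and $\alpha_0>0$, depending only on the data, with the following property. Let $\xi\in\partial\Om$ and $0<r<\diam(\Om)/L$. If $u,v$ are positive solutions of~\eqref{eq:main} in $\Om\cap B(\xi,Lr)$ that vanish continuously on $\partial\Om\cap B(\xi,Lr)$, then
\[
\left|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\right|\le C\left(\frac{|x-y|}{r}\right)^{\alpha_0}\qquad\text{for }x,y\in\Om\cap B(\xi,r).
\]
\end{thm}

The restriction $p\le4$ is sharp, even for~\eqref{eq:model} in a half-space.

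\begin{thm}\label{thm:B}
Let $n\ge3$ and $p>4$. There exist an operator~\eqref{eq:model} with $\det\mathsf M=1$, a number $\delta>0$, and positive solutions $u,v$ in the half-space $\R^n_+$ that vanish continuously on $\partial\R^n_+$, such that $u=v$ on one ray from the origin and $u=(1+\delta)v$ on another.
\end{thm}

A \emph{kernel function} with pole $\xi\in\partial\Om$ is a positive solution in $\Om$ that tends to zero at every point of $\partial\Om\setminus\{\xi\}$. The Martin boundary problem, in the form studied in~\cite{LN}, asks whether such a function is unique up to a constant factor.

\begin{cor}\label{cor:C}
Let $p=n\ge3$.
\begin{enumerate}
\item Suppose $n\le4$. For every $\A$ satisfying~\eqref{eq:struct} and every bounded uniform domain $\Om$ with uniformly $n$-thick complement, each $\xi\in\partial\Om$ is the pole of exactly one kernel function, up to a constant factor. The conformal Martin boundary of $\Om$ is $\partial\Om$.
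\item Suppose $n\ge5$. There is an operator~\eqref{eq:model} with $\det\mathsf M=1$ on the unit ball that has two non-proportional kernel functions with the same pole.
\end{enumerate}
\end{cor}

Both theorems depend on whether the weight $|\nabla v|^{p-2}$ of the linearized equation can cut the domain into pieces that do not communicate. If a function $\varphi$ has small energy for this weight and $p\le4$, then $\varphi\nabla v$ has small curl, so it is close to a gradient. From this we derive a Sobolev inequality and a substitute for the Poincar\'e inequality, with no lower bound on $|\nabla v|$. Weighted Sobolev inequalities of this kind go back to Damascelli and Sciunzi~\cite{DS}, whose proof uses second derivatives of the solution.

For the counterexample we use the weight $|y|^a$ that occurs in the Euclidean extension problem for fractional operators. If $1<a<p-1$, the line $\{y=0\}$ has positive $p$-capacity for this weight but zero $2$-capacity. A planar quasiconformal map taking the line to a snowflake converts the weight into bounded coefficients when $a<(p-2)/2$. Both conditions can be met precisely when $p>4$. The snowflake is then a critical curve along which $v$ is not constant, as in the examples of Whitney~\cite{Wh} and Norton~\cite{No}.

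We do not settle the cases $1<p<2$, or $2<p<n$ with $p\le4$. Theorem~\ref{thm:B} makes no claim about the Euclidean $p$-Laplacian, and we do not claim that the two functions in Corollary~\ref{cor:C}(2) are limits of Green functions.

Section~\ref{sec:prelim} collects the known estimates that we use, and Section~\ref{sec:ineq} contains the two weighted inequalities. Theorem~\ref{thm:A} is proved in Section~\ref{sec:holder}, which ends with an application to the reflected problem. Theorem~\ref{thm:B} is proved in Section~\ref{sec:example}, and Corollary~\ref{cor:C} in Section~\ref{sec:martin}.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. In Sections~\ref{sec:prelim}--\ref{sec:holder} the constants $C,c>0$ depend only on the \emph{data}, by which we mean $n$, $p$ and the constants $\Lambda,A_0,c_0$ below. Further dependence is shown by a subscript. We put $f^\pm=\max\{\pm f,0\}$.

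\subsection{The operators}
Throughout, $p>2$. The map $\A:\R^n\times\R^n\to\R^n$ is measurable in $x$, satisfies $\A(x,tX)=|t|^{p-2}t\,\A(x,X)$ for $t\in\R$, and obeys
\begin{equation}\label{eq:struct}
\begin{aligned}
(\A(x,X)-\A(x,Y))\cdot(X-Y)&\ge\Lambda^{-1}(|X|+|Y|)^{p-2}|X-Y|^2,\\
|\A(x,X)-\A(x,Y)|&\le\Lambda(|X|+|Y|)^{p-2}|X-Y|.
\end{aligned}
\end{equation}
The operators~\eqref{eq:model} are of this type. A \emph{solution} is a continuous weak solution of~\eqref{eq:main} in $W^{1,p}_{\rm loc}$. We use the Harnack inequality, the comparison principle and the solvability of the Dirichlet problem as presented in~\cite{HKM}.

\subsection{Uniform domains and boundary estimates}
Put $d(x)=\dist(x,\partial\Om)$. The domain $\Om$ is \emph{uniform} if any $x,y\in\Om$ are joined by a curve of length at most $A_0|x-y|$ such that, for each point $z$ of the curve, one of the two subarcs ending at $z$ has length at most $A_0d(z)$. Its complement is \emph{uniformly $p$-thick} if
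\[
\operatorname{cap}_p\bigl(\overline B(\xi,r)\setminus\Om,\,B(\xi,2r)\bigr)\ge c_0r^{n-p}\qquad\text{for all }\xi\in\partial\Om\text{ and }r>0.
\]
For $r<\diam\Om$ we fix a point $a_r=a_r(\xi)\in\Om\cap B(\xi,r)$ with $d(a_r)\ge cr$.

We call $v$ \emph{admissible} in a ball $B$ if it is a positive solution in $\Om\cap B$ that vanishes continuously on $\partial\Om\cap B$. We extend it by zero. Then $v\in W^{1,p}_{\rm loc}(B)$, and any $W^{1,p}$ function with compact support in $B$ that is bounded in modulus by a multiple of $v$ may be used as a test function.

There are constants $L_0,C_0\ge1$, $0<\alpha<1\le\beta$ and $p_1>p$ for which the following hold. Let $L_0r<\diam\Om$, let $u,v$ be admissible in $B(\xi,L_0r)$, put $B=B(\xi,r)$, and let $x\in\Om\cap B$. Then
\begin{gather}
(d(x)/r)^\beta\lesssim v(x)/v(a_r)\lesssim(d(x)/r)^\alpha,\label{eq:growth}\\
\Bigl(r^{-n}\int_B|\nabla v|^{p_1}\Bigr)^{1/p_1}\lesssim\frac{v(a_r)}r\lesssim\Bigl(r^{-n}\int_B|\nabla v|^{p}\Bigr)^{1/p},\label{eq:meyers}\\
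C_0^{-1}\,\frac{u(a_r)}{v(a_r)}\le\frac{u(x)}{v(x)}\le C_0\,\frac{u(a_r)}{v(a_r)},\label{eq:bhp}\\
|\{y\in\Om\cap B:d(y)<tr\}|\lesssim t^\alpha r^n\quad\text{for }0<t<1,\label{eq:layer}\\
\osc_{B(x,td(x))}v\lesssim t^\alpha v(x)\quad\text{for }0<t\le1/2.\label{eq:interior}
\end{gather}
Estimate~\eqref{eq:growth} combines Harnack chains, the Carleson estimate and boundary H\"older continuity; see~\cite[Chapter~6]{HKM}, \cite{AS} and the proof of~\cite[Theorem~6]{Ha}. The first inequality in~\eqref{eq:meyers} is the higher integrability of the gradient up to a thick boundary~\cite{KK}. The second follows from Maz'ya's capacitary Poincar\'e inequality, which also gives
\begin{equation}\label{eq:mazya}
\int_{B(x,2d(x))}|f|^p\lesssim d(x)^p\int_{B(x,2d(x))}|\nabla f|^p
\end{equation}
for continuous $f\in W^{1,p}$ that vanish outside $\Om$. Estimate~\eqref{eq:bhp} is Hara's boundary Harnack principle~\cite[Theorem~6]{Ha}. Estimate~\eqref{eq:layer} follows from the porosity of $\partial\Om$, see~\cite[Section~2]{Ha}, and~\eqref{eq:interior} is the interior H\"older estimate.

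Applying~\eqref{eq:growth} at a boundary point nearest to $z$ shows that
\begin{equation}\label{eq:carleson}
v(x)\lesssim v(z)\qquad\text{if }|x-z|\le(A_0+2)d(z),
\end{equation}
provided $v$ is admissible in a sufficiently large ball.

\subsection{Vector fields with small curl}

\begin{lem}\label{lem:hodge}
Let $p>2$ and $p\ge n$, and let $B$ be a ball. If $X\in L^p(B;\R^n)$ and $\curl X\in L^{p/2}(B)$, then $X=\nabla\Phi+E$ with
\[
\|\Phi\|_{W^{1,p}(B)}\le C_B\|X\|_{L^p(B)},\qquad\|E\|_{L^p(B)}\le C_B\|\curl X\|_{L^{p/2}(B)}.
\]
\end{lem}

\begin{proof}
Regard $X$ as a $1$-form. The homotopy operator $T$ of Iwaniec and Lutoborski~\cite{IL} maps $L^q(B)$ boundedly to $W^{1,q}(B)$ for $1<q<\infty$, and $X=dTX+TdX$. Take $\Phi=TX$ and $E=TdX$. Since $p\ge n$, we have $W^{1,p/2}(B)\subset L^p(B)$.
\end{proof}

\subsection{Standing assumptions}
In Sections~\ref{sec:ineq} and~\ref{sec:holder} the hypotheses of Theorem~\ref{thm:A} are in force, $0\in\partial\Om$, and $B_r=B(0,r)$. We call $v$ \emph{normalized on $B_R$} if $L_0R<\diam\Om$, $v$ is admissible in $B_{L_0R}$, and $v(a_1)=1$. We write
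\[
g=|\nabla v|,\qquad d\mu=g^p\,dx,\qquad\kappa_*=\frac{2p}{p-2}.
\]

\section{Inequalities for the weight $|\nabla v|^{p-2}$}\label{sec:ineq}

The hypothesis $p\le4$ is used only in the following instance of H\"older's inequality. For every measurable set $U$,
\begin{equation}\label{eq:key}
\bigl\|\,g\,|\nabla\varphi|\,\bigr\|_{L^{p/2}(U)}\le\Bigl(\int_Ug^{p-2}|\nabla\varphi|^2\Bigr)^{1/2}\mu(U)^{2/p-1/2}.
\end{equation}
Indeed, $(g|\nabla\varphi|)^{p/2}=(g^{p-2}|\nabla\varphi|^2)^{p/4}(g^p)^{1-p/4}$.

\begin{prop}\label{prop:sobolev}
Let $v$ be normalized on $B_2$, and let $2<\kappa<\kappa_*$. For every bounded $\psi\in W^{1,p}_0(\Om\cap B_1)$,
\[
\|\psi\|_{L^\kappa(\mu)}^2\le C_\kappa\int g^{p-2}|\nabla\psi|^2 .
\]
\end{prop}

\begin{proof}
First let $\varphi\in W^{1,p}_0(\Om\cap B_1)$ with $0\le\varphi\le1$. Put $U=\{\varphi>0\}$, $m=\mu(U)\lesssim1$ and $\mathcal E=\int g^{p-2}|\nabla\varphi|^2$. The field $\varphi\nabla v$ has curl $\nabla\varphi\wedge\nabla v$. By Lemma~\ref{lem:hodge} and~\eqref{eq:key}, we have $\varphi\nabla v=\nabla\Phi+E$ in $B_1$, where
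\[
\|\Phi\|_{W^{1,p}}\lesssim m^{1/p},\qquad\|E\|_{L^p}\lesssim\mathcal E^{1/2}m^{2/p-1/2}.
\]
Define $q<\infty$ by $1/q=1/\kappa-1/\kappa_*$. Since $p\ge n$, the Sobolev embedding and~\eqref{eq:meyers} give $\|\Phi\|_{L^q(B_1,\mu)}\le C_\kappa m^{1/p}$.

Let $J=\A(x,\nabla v)$. Testing the equation with $\varphi$ times a truncation of $\Phi$, and then removing the truncation, gives $\int\varphi J\cdot\nabla\Phi=-\int\Phi J\cdot\nabla\varphi$. Therefore
\begin{align*}
\int\varphi^2\,d\mu&\lesssim\int\varphi J\cdot(\nabla\Phi+E)
\lesssim\mathcal E^{1/2}\Bigl(\int_U\Phi^2\,d\mu\Bigr)^{1/2}+m^{1-1/p}\|E\|_{L^p}\\
&\le C_\kappa\,\mathcal E^{1/2}m^{1/2+1/p-1/q}=C_\kappa\,\mathcal E^{1/2}m^{1-1/\kappa}.
\end{align*}

We finish by the truncation argument of~\cite{BCLS}. For $j\in\Z$ let $b_j=2^{j\kappa}\mu(\{|\psi|>2^j\})$, and let $\mathcal E_j$ be the integral of $g^{p-2}|\nabla\psi|^2$ over $\{2^j<|\psi|<2^{j+1}\}$. Taking $\varphi=\min\{1,(2^{-j}|\psi|-1)^+\}$ above yields $b_{j+1}\le C_\kappa\mathcal E_j^{1/2}b_j^{1-1/\kappa}$. The sum $\sum b_j$ is finite, and by H\"older's inequality
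\[
\Bigl(\sum b_j\Bigr)^{1/\kappa}\le C_\kappa\Bigl(\sum\mathcal E_j^{\kappa/2}\Bigr)^{1/\kappa}\le C_\kappa\Bigl(\sum\mathcal E_j\Bigr)^{1/2}.\qedhere
\]
\end{proof}

The next result says that a function of small energy cannot separate two sets that both have substantial $\mu$-measure.

\begin{prop}\label{prop:poincare}
For every $\sigma>0$ there are $R\ge4$ and $\delta>0$, depending only on $\sigma$ and the data, with the following property. Let $v$ be normalized on $B_R$. Let $\varphi\in W^{1,p}_{\rm loc}(\Om\cap B_R)$ take values in $[0,1]$, with $v|\nabla\varphi|\in L^p(\Om\cap B_R)$ and
\[
\int_{\Om\cap B_R}v^2g^{p-2}|\nabla\varphi|^2\le\delta^2.
\]
Then $\mu(\{\varphi=i\}\cap B_1)\le\sigma$ for $i=0$ or for $i=1$.
\end{prop}

\begin{proof}
Let $K\ge4$ be a parameter, and let $R$ be a large multiple of $K$, the factor depending on the data. Put $s=\sup_{B_1}v$, so that $1\le s\lesssim1$. Define
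\[
F(t)=\min\{(t-s)^+,s\},\qquad\theta=\min\{(3\varphi-1)^+,1\}.
\]
The field $\theta\nabla F(v)$ vanishes outside $\{s<v<2s\}$. By~\eqref{eq:key}, its curl has norm at most $C_K\delta$ in $L^{p/2}(B_R)$. Lemma~\ref{lem:hodge} gives
\[
\theta\nabla F(v)=\nabla\Phi+E\quad\text{in }B_R,\qquad\|E\|_{L^p(B_R)}\le C_K\delta .
\]
In $B_1$ we have $\nabla\Phi=-E$. After subtracting a constant from $\Phi$, we therefore have $\|\Phi\|_{L^p(B_1)}\le C_K\delta$.

We next show that $\Phi$ is almost constant where $v$ is large. Let $x\in\Om\cap B_K$, and join $x$ to $a_K$ by a uniform curve. Each point $z$ of the curve lies within distance $A_0d(z)$ of $x$ or of $a_K$. By~\eqref{eq:carleson}, \eqref{eq:growth} and Harnack's inequality, $v\ge c\,v(x)$ on $B(z,d(z)/2)$. So there is $S$, with $2s<S\lesssim1$ and independent of $K$, such that $v>2s$ on all these balls whenever $x$ belongs to
\[
H=\{v\ge S\}\cap B_K.
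\]
On these balls $\nabla\Phi=-E$, and by~\eqref{eq:growth} their radii are at least $c_K>0$. Thus $H$ is covered by at most $C_K$ of them, each joined to $B(a_K,d(a_K)/2)$ by a chain of at most $C_K$ such balls. The ordinary Poincar\'e inequality now gives a number $b$ with $\|\Phi-b\|_{L^p(H)}\le C_K\delta$. The set
\[
N=\{x\in B_1:|\Phi|>\tfrac18\}\cup\{x\in H:|\Phi-b|\ge\tfrac14\}
\]
has Lebesgue measure at most $C_K\delta^p$. Hence $\mu(N)\le C_K\delta^c$ by~\eqref{eq:meyers}.

Now put
\[
\varphi_0=(1-3\varphi)^+,\quad\Phi_0=\Phi,\qquad\varphi_1=(3\varphi-2)^+,\quad\Phi_1=\Phi-F(v).
\]
For both values of $i$ we have $\nabla\Phi_i=-E$ almost everywhere on $\{\varphi_i>0\}$, and $\Phi_i=\Phi$ in $B_1$. Since $s\ge1$, we can choose $i\in\{0,1\}$ with $|b-is|\ge1/2$. Let
\[
\psi=\varphi_i\,\min\{1,(2-8|\Phi_i|)^+\}.
\]
Then $\psi=1$ on $(\{\varphi=i\}\cap B_1)\setminus N$, $\psi=0$ on $H\setminus N$, and $|\nabla\psi|\le3|\nabla\varphi|+8|E|$.

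Since $p\ge n$, there is a Lipschitz function $0\le\eta\le1$, equal to $1$ on $B_1$ and supported in $B_K$, with $\int|\nabla\eta|^p=e(K)\to0$ as $K\to\infty$. Testing the equation with $\min\{v,S\}\psi^p\eta^p$ gives
\[
\int_{\{v<S\}}\psi^p\eta^p\,d\mu\lesssim\int g^{p-1}(\psi\eta)^{p-1}|\nabla\eta|+\int_{\Om\cap B_K}g^{p-1}\bigl(v|\nabla\varphi|+|E|\bigr).
\]
The last integral is at most $C_K\delta$. In the first integral on the right, the part over $\{v<S\}$ is absorbed by Young's inequality, at the cost of $Ce(K)$. The part over $H$ is at most $C_K\,\mu(N)^{1-1/p}$. Consequently
\[
\mu(\{\varphi=i\}\cap B_1)\le Ce(K)+C_K\delta^{c}.
\]
Choose first $K$ large and then $\delta$ small.
\end{proof}

\section{H\"older continuity of quotients}\label{sec:holder}

For two admissible functions $u,v$ we write
\[
h=u/v,\qquad\rho=(|\nabla u|+|\nabla v|)^{p-2},\qquad d\nu=(|\nabla u|+|\nabla v|)^p\,dx .
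\]
H\"older's inequality gives
\begin{equation}\label{eq:rho}
\int_U\rho f^2|Y|^2\le\|f\|^2_{L^{\kappa_*}(U,\nu)}\,\|Y\|^2_{L^p(U)}.
\end{equation}

The weight $\rho$ may vanish on open sets, so we do not reduce the oscillation of $h$ pointwise at each scale. We reduce it outside a set of very small $\nu$-measure, and allow such a set in the hypothesis too. The pointwise conclusion is obtained at a smaller scale.

\begin{lem}\label{lem:step}
Let $N=\beta p+1$. There are positive constants $R,\eps,\delta_0,r_0,c_1,C_1$, depending only on the data, with the following property. Let $v$ be normalized on $B_{4R}$, let $u$ be admissible in $B_{4L_0R}$, and assume $C_0^{-1}\le h\le C_0$ in $\Om\cap B_{4R}$. Let $I=[m_1,m_2]\subset[C_0^{-1},C_0]$ have length $\omega>0$, and suppose that
\begin{equation}\label{eq:hyp}
\int_{\Om\cap B_{4R}}\Bigl(\frac{\dist(h,I)}{\omega}\Bigr)^{2\kappa_*}d\nu\le\delta_0 .
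\end{equation}
Then one of the two functions $k=(h-m_1)/\omega$ and $k=(m_2-h)/\omega$ satisfies both of the following:
\begin{enumerate}
\item[(i)] $\nu(\{k<\eps/4\}\cap B_r)\le r^N$ for $0<r\le r_0$;
\item[(ii)] $k\ge\eps/4$ in $\Om\cap B(0,c_1\omega^{C_1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $k$ so that $\mu(\{k\ge1/2\}\cap B_1)\ge\mu(B_1)/2$. By~\eqref{eq:meyers} this is at least a constant $c_2>0$. We take $\eps<1/(8C_0^2)$ and $\delta_0=\eps^{2\kappa_*}$.

For $|t|\le\eps$, the function $w_t=v(k-t)$ equals $\pm(u-t'v)/\omega$ for a constant $t'\simeq1$. By~\eqref{eq:struct}, the field $F_t=\pm(\A(x,\nabla u)-\A(x,t'\nabla v))/\omega$ is divergence free in $\Om\cap B_{4R}$, and
\begin{equation}\label{eq:lin}
F_t\cdot\nabla w_t\gtrsim\rho|\nabla w_t|^2,\qquad|F_t|\lesssim\rho|\nabla w_t|,\qquad(\omega|\nabla w_t|)^{p-2}\lesssim\rho .
\end{equation}
In particular, for bounded $\zeta\in W^{1,p}$ with compact support in $B_{4R}$,
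\begin{equation}\label{eq:cacc}
\int\rho|\nabla w_t^-|^2\zeta^2\lesssim\int\rho(w_t^-)^2|\nabla\zeta|^2 .
\end{equation}

\emph{Step 1: the set $\{k\le\eps\}$ has small measure.} Let $0<\sigma<c_2$, to be fixed in Step~2, and let $R$ and $\delta$ be given by Proposition~\ref{prop:poincare}. We use Moser's logarithmic estimate. Put $w=w_{-\eps}=v(k+\eps)$ and $G=\{k>-\eps/2\}$. Let $\eta$ be a cutoff function equal to $1$ on $B_R$ and supported in $B_{2R}$. Test $F_{-\eps}$ with $v\eta^2/\max\{k+\eps,\eps/2\}$. This function equals $(v\eta)^2/w$ on $G$ and $2v\eta^2/\eps$ elsewhere. Hence
\[
\int_G\rho\,(v\eta)^2|\nabla\log w|^2\lesssim\int\rho|\nabla(v\eta)|^2+\frac1\eps\int_{\Om\setminus G}\rho|\nabla w|\,|\nabla(v\eta^2)|.
\]
Outside $G$ we have $\nabla w=-\nabla w_0^-+\eps\nabla v$. By~\eqref{eq:cacc}, \eqref{eq:rho} and~\eqref{eq:hyp},
\[
\int_{B_{2R}}\rho|\nabla w_0^-|^2\le C_R\,\delta_0^{1/\kappa_*}=C_R\,\eps^2.
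\]
So the right side of the preceding estimate is at most $C_R$. Since also $\int_{B_R}\rho v^2|\nabla\log v|^2\le C_R$, we obtain
\[
\int_{G\cap B_R}\rho v^2|\nabla\log(k+\eps)|^2\le C_R .
\]
Let $\varphi$ equal $1$ where $k\le\eps$, equal $0$ where $k\ge1/2$, and be affine in $\log(k+\eps)$ in between. Then $v|\nabla\varphi|\in L^p(\Om\cap B_R)$, and the energy of $\varphi$ in Proposition~\ref{prop:poincare} is at most $C_R/\log^2(1/(4\eps))$. As $\sigma<c_2$, the proposition shows, for $\eps$ small depending on $\sigma$, that
\begin{equation}\label{eq:small}
\mu(\{k\le\eps\}\cap B_1)\le\sigma .
\end{equation}

\emph{Step 2: iteration toward the boundary.} The constants $C$ in this step do not depend on $\sigma$, $R$ or $\eps$. For a small $s_0\in(0,1)$ and $j\ge0$, put
\begin{gather*}
\tau_j=\frac12+\frac1{2(j+1)},\qquad s_j=2^{-j}s_0,\qquad D_j=\Om\cap B_{\tau_j}\cap\{v<s_j\},\\
W_j=v\,(\tau_j-k/\eps)^+=\eps^{-1}w^-_{\eps\tau_j},\qquad Y_j=\int_{D_j}W_j^{\kappa_*}\,d\nu .
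\end{gather*}
Fix $N'$ so large that
\[
N'\ge p+\kappa_*+1,\qquad\alpha(N'-\kappa_*)\ge N+1,\qquad2N'/\kappa_*\ge p+1.
\]
We claim that the constants can be chosen so that
\begin{equation}\label{eq:Yj}
Y_j\le s_j^{N'}\qquad\text{for all }j\ge0.
\end{equation}
Since $W_j\le W_0\le v(1+k^-/\eps)$, hypothesis~\eqref{eq:hyp} gives
\begin{equation}\label{eq:moment}
\int_{B_2}W_0^{2\kappa_*}\,d\nu\le C .
\end{equation}

Assume~\eqref{eq:Yj} for some $j$, and write $W=W_{j+1}$. Let $\zeta=\eta\,\psi(v)$. Here $\eta$ is a cutoff function between $B_{\tau_{j+1}}$ and $B_{\tau_j}$ with $|\nabla\eta|\lesssim(j+1)^2$, and $\psi$ decreases linearly from $1$ at $s_{j+1}$ to $0$ at $s_j$. On the set $\{W>0,\ v>s_{j+1}\}$ we have $W_j\gtrsim s_j(j+1)^{-2}$. Also $|D_j|\lesssim s_j^{\alpha/\beta}$ by~\eqref{eq:growth} and~\eqref{eq:layer}. Therefore
\[
\int_{\{W>0\}}|\nabla\zeta|^p\lesssim(j+1)^{2p}s_j^{\alpha/\beta}+s_j^{-p}\Bigl(\frac{(j+1)^2}{s_j}\Bigr)^{\kappa_*}Y_j\lesssim s_j^{c_3p},
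\]
where $c_3>0$ depends only on the data. By~\eqref{eq:cacc} and~\eqref{eq:rho},
\begin{equation}\label{eq:energy}
\int\rho|\nabla(W\zeta)|^2\lesssim s_j^{2c_3}\,Y_j^{2/\kappa_*}.
\end{equation}
Apply Proposition~\ref{prop:sobolev} to $v$ and to $u/u(a_1)$, and add the results. This gives $\|W\zeta\|_{L^\kappa(\nu)}\le C_\kappa s_j^{c_3}Y_j^{1/\kappa_*}$ for $2<\kappa<\kappa_*$. Interpolating with~\eqref{eq:moment}, we get
\[
Y_{j+1}\le C_\kappa\bigl(s_j^{c_3\kappa_*}Y_j\bigr)^{\vartheta},
\]
where $\vartheta\to1$ as $\kappa\to\kappa_*$. Fix $\kappa$ so that $\vartheta(N'+c_3\kappa_*)\ge N'+c_3$. Then fix $s_0$ so that $C_\kappa s_0^{c_3}\le2^{-N'}$. With these choices $Y_{j+1}\le s_{j+1}^{N'}$.

It remains to start the induction. On $\{k<\eps\}$ we have $|\nabla u|\lesssim|\nabla v|+\omega|\nabla w_\eps^-|$. Since $w_\eps^-=\eps W_0$, estimates~\eqref{eq:small}, \eqref{eq:lin}, \eqref{eq:cacc} and~\eqref{eq:moment} give
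\[
\nu(\{k<\eps\}\cap B_1)\lesssim\sigma+\int_{B_1}\rho|\nabla w_\eps^-|^2\lesssim\sigma+\eps^2 .
\]
By~\eqref{eq:moment} again, $Y_0\lesssim(\sigma+\eps^2)^{1/2}$. We now fix $\sigma$, and then $\eps$, so small that $Y_0\le s_0^{N'}$ and Step~1 applies. This proves~\eqref{eq:Yj}.

\emph{Step 3: proof of (i).} On $\{k<\eps/4\}$ we have $W_j\ge v/4$. Summing~\eqref{eq:Yj} over the bands $\{s_{j+1}\le v<s_j\}$ yields
\[
\nu(\{k<\eps/4\}\cap B_{1/2}\cap\{v<s\})\lesssim s^{N'-\kappa_*}\qquad\text{for }s\le s_0.
\]
Since $v\lesssim r^\alpha$ on $B_r$ and $\alpha(N'-\kappa_*)\ge N+1$, this gives (i).

\emph{Step 4: proof of (ii).} Suppose that $x\in\Om\cap B_{1/8}$, that $k(x)<\eps/4$, and that $v(x)$ is smaller than a suitable constant. Put $B=B(x,2d(x))$. By~\eqref{eq:carleson} there is $j$ with $s_j\simeq v(x)$ and $\Om\cap B\subset D_{j+1}$. Let $W=W_{j+1}$. By~\eqref{eq:lin} and~\eqref{eq:energy},
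\[
\int_B|\nabla W|^p\lesssim(\eps\omega)^{2-p}\int_B\rho|\nabla W|^2\lesssim(\eps\omega)^{2-p}v(x)^{p+1}.
\]
On the other hand $W(x)\ge v(x)/4$. By~\eqref{eq:interior}, applied to $u$ and $v$, we have $W\ge v(x)/8$ on $B(x,td(x))$ with $t=c(\eps\omega)^{1/\alpha}$. Now~\eqref{eq:mazya} and $d(x)^{p-n}\le1$ give
\[
t^nv(x)^p\lesssim(\eps\omega)^{2-p}v(x)^{p+1}.
\]
Thus $v(x)\ge c\,\omega^C$. Since $v(x)\lesssim|x|^\alpha$, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first prove decay of the oscillation at one boundary point. Let $v$ be normalized on $B_{4R}$ and let $u$ be admissible in $B_{4L_0R}$. By~\eqref{eq:bhp}, after multiplying $u$ by a constant we have $h\in I_0:=[C_0^{-1},C_0]$ in $\Om\cap B_{4R}$.

Fix a small $\theta$ with $4R\theta\le r_0$. The $i$th \emph{rescaling} dilates $B_{\theta^i}$ to $B_1$ and divides both $u$ and $v$ by $v(a_{\theta^i})$. It preserves the data and the values of $h$. In the original coordinates, it replaces $\nu$ by
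\[
\nu_i=v(a_{\theta^i})^{-p}\,\theta^{i(p-n)}\,\nu.
\]
By~\eqref{eq:growth} and $p\ge n$, we have $\nu_i\le C\theta^{-\beta p(i-j)}\nu_j$ for $j<i$.

We construct nested intervals $I_i$ of length $\omega_i=(1-\eps/4)^i\omega_0$. If Lemma~\ref{lem:step} applies to the $i$th rescaling and $I_i$, we obtain $I_{i+1}$ by removing from $I_i$ the end piece corresponding to $0\le k<\eps/4$. Hypothesis~\eqref{eq:hyp} is trivial for $i=0$. Suppose $I_0,\dots,I_i$ have been constructed. A value of $h$ outside $I_i$ lies in $I_j\setminus I_{j+1}$ for some $j<i$, and then $\dist(h,I_i)/\omega_i\le2^{i-j}$. By conclusion (i) at step $j$, with $l=i-j$,
\[
\int_{\Om\cap B_{4R\theta^i}}\Bigl(\frac{\dist(h,I_i)}{\omega_i}\Bigr)^{2\kappa_*}d\nu_i\le C\sum_{l\ge1}2^{2\kappa_*l}\,\theta^{-\beta pl}\,(4R\theta^l)^N .
\]
Since $N=\beta p+1$, this is at most $\delta_0$ if $\theta$ is small. So the construction continues indefinitely.

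By conclusion (ii) at the steps $j<i$, the function $h$ takes values in $I_i$ on $\Om\cap B(0,c_1\theta^i\omega_i^{C_1})$. Both $\omega_i$ and these radii decay geometrically. Hence $\osc_{\Om\cap B_s}\log h\lesssim s^{\alpha_1}$ for $s\le1$, where $\alpha_1>0$ depends only on the data.

Now let $u,v$ be as in the theorem, with $L$ large, and let $x,y\in\Om\cap B(\xi,r)$. Applying the estimate just proved at a boundary point nearest to $x$, we get
\[
|\log h(x)-\log h(y)|\lesssim\Bigl(\frac{d(x)+|x-y|}{r}\Bigr)^{\alpha_1}.
\]
If $d(x)^2\le2r|x-y|$, this is the desired estimate with exponent $\alpha_1/2$. Otherwise~\eqref{eq:interior} gives the bound $C(|x-y|/d(x))^\alpha\lesssim(|x-y|/r)^{\alpha/2}$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:A} applies to the Euclidean model of the reflected problem of~\cite{KLS} with smoothness $1-1/p$. Let $F\subset\R^{n-1}$ be closed, unbounded and Ahlfors regular of codimension in $(0,p-1)$. Put $Z=\R^{n-1}\setminus F$, and use the half-space, with any operator~\eqref{eq:model}, as the filling. The extension of a solution of the homogeneous problem has zero flux through $Z$. Its even reflection therefore solves an equation of the same type in $\R^n\setminus F$. This domain is uniform because $F$ is porous in $\R^{n-1}$, and $F$ is uniformly $p$-thick because its dimension exceeds $n-p$. Thus, for $p$ as in Theorem~\ref{thm:A}, two solutions with positive extensions that vanish on a relatively open part of $F$ have a locally H\"older continuous quotient up to that part.
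\end{remark}

\section{A counterexample for $p>4$}\label{sec:example}

It suffices to prove Theorem~\ref{thm:B} for $n=3$. For $n>3$ one uses the matrix $\mathsf M\oplus\mathrm{Id}$ and functions independent of the extra variables.

Since $p>4$, we can fix $\gamma\in(1/2,1)$ with
\[
a:=(p-2)(1-\gamma)>1.
\]
We then fix $\epsilon\in(0,1/4)$ so small that
\begin{equation}\label{eq:param}
\lambda:=1-\frac{2-2\epsilon}{p-1}\quad\text{and}\quad\sigma:=\frac\lambda2-\epsilon\quad\text{satisfy}\quad(1+a)\sigma>\lambda .
\end{equation}
Note that $1/3<\lambda<1$ and $(\lambda-1)(p-1)=2\epsilon-2$. In this section, constants depend only on $p$ and on the fixed choices made in the construction.

We first construct a function $v$ and a divergence free field $J$ with
\begin{equation}\label{eq:compat}
|J|\simeq|\nabla v|^{p-1},\qquad J\cdot\nabla v\simeq|\nabla v|^p>0\qquad\text{almost everywhere}.
\end{equation}
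These determine an operator for which $v$ is a solution. Two rays will be surrounded by nested tubes on whose walls $\nabla v$ degenerates. The walls will shield the rays from perturbations of $v$.

\subsection{A snowflake map}
Let $\Gamma=[0,\infty)\times\{0\}$ and $\Pi=[-1,\infty)\times[-1,1]$. Put $\mathsf d=\min\{1,\dist(\cdot,\Gamma)\}$.

\begin{lem}\label{lem:snow}
There is an orientation preserving quasiconformal map $G:\R^2\to\R^2$ with $|DG|\simeq\mathsf d^{\gamma-1}$ almost everywhere. It is the identity outside $\Pi$, and it maps each rectangle $[i,i+1]\times[-1,1]$, for integers $i\ge-1$, onto itself.
\end{lem}

\begin{proof}
Let $\mathsf k:[0,1]\to\R^2$ be the natural parametrization of the von Koch arc from $(0,0)$ to $(1,0)$ that consists of four copies of itself with ratio $4^{-\gamma}\in(1/4,1/2)$. Then $|\mathsf k(s)-\mathsf k(t)|\simeq|s-t|^\gamma$. The arc lies in an isosceles triangle over the unit segment with base angles less than $\pi/4$.

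Let $Q$ be either of the squares $[0,1]\times[0,1]$ and $[0,1]\times[-1,0]$. Define $f$ on $\partial Q$ to be $\mathsf k$ on the side contained in $\Gamma$, the identity on the opposite side, and $(i,y)\mapsto(i,|y|^{\gamma-1}y)$ on the vertical sides. The angle condition gives
\[
|f(x)-f(x')|\simeq|x-x'|\bigl(|x-x'|+\mathsf d(x)+\mathsf d(x')\bigr)^{\gamma-1}.
\]
So $f$ is a quasisymmetric embedding. By Tukia's theorem~\cite{Tu}, transferred from the half-plane to $Q$, it extends to a quasisymmetric map $G$ of $Q$ that is biLipschitz in the quasihyperbolic metrics of the interiors. Let $x$ be an interior point, $x^*$ a nearest point of $\partial Q$, and $r=|x-x^*|$. Then
\[
|DG(x)|\simeq r^{-1}\diam f(\partial Q\cap B(x^*,r))\simeq(r+\mathsf d(x^*))^{\gamma-1}\simeq\mathsf d(x)^{\gamma-1}.
\]
Repeat these two maps periodically on $[0,\infty)\times[-1,1]$. On $[-1,0]\times[-1,1]$ put $G(x)=\|x\|_\infty^{\gamma-1}x$. The pieces agree on their common sides, and segments are removable for quasiconformal homeomorphisms.
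\end{proof}

In particular $G^{-1}$ is Lipschitz. At the point $G(x)$, both singular values of $DG^{-1}$ are comparable to $\mathsf d(x)^{1-\gamma}$.

\subsection{A flow with two attracting rays}
Write $x=(x',z)\in\R^2\times(0,\infty)$ and $X=x'/z$. Choose smooth functions $\phi$ and $m$ on $[0,\infty)$ as follows. The function $\phi$ is positive and nonincreasing, equals $1$ on $[0,4]$, and equals a multiple of $t^{\lambda-1}$ for large $t$. The function $m$ has $m'>0$ on $(0,\infty)$, equals $t^2/2$ on $[0,4]$, and equals $t^{2\epsilon}/(2\epsilon)$ for large $t$. Let $P_\pm=(\pm2,0)$. Choose a smooth $\Theta$ with compact support in $\{|X|<4\}$ such that $\nabla^\perp\Theta=\epsilon P_\pm$ on $\{|X-P_\pm|\le1\}$. Define
\begin{gather*}
b=\frac{m'(|X|)}{|X|},\qquad V=-2\epsilon\,m(|X|)\frac{X}{|X|^2}+\nabla^\perp\Theta,\\
v_0=z^\lambda\phi(|X|),\qquad J_0=z^{2\epsilon-2}\,(bX+V,\ b).
\end{gather*}
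Direct computation gives
\[
\dv J_0=z^{2\epsilon-3}(2\epsilon b+\dv_XV)=0,\qquad J_0\cdot\nabla v_0=z^{2\epsilon+\lambda-3}(\lambda b\phi+V\cdot\nabla_X\phi)>0 .
\]
For large $|X|$ we have $v_0=cz|x'|^{\lambda-1}$ and $J_0=(0,0,|x'|^{2\epsilon-2})$. By homogeneity and compactness, $(v_0,J_0)$ satisfies~\eqref{eq:compat}, and $v_0\simeq z|x|^{\lambda-1}$.

Consider the cones $\mathcal C_\pm=\{|x'-zP_\pm|<z\}$. In each of them we use the sheared coordinates $(x'-zP_\pm,z)$, which preserve volume. Let $(\varrho,\vartheta,z)$ be the corresponding cylindrical coordinates, and put $q=\varrho z^{\epsilon-1}$. The cone is then $\{q<z^\epsilon\}$. In it $v_0=z^\lambda$, and $J_0$ is the field
\begin{equation}\label{eq:stream}
\varrho^{-1}\bigl(-\partial_z\Psi\;e_\varrho+\partial_\varrho\Psi\;e_z\bigr)
\end{equation}
with stream function $\Psi=q^2/2$.

\subsection{The walls and the operator}
In either cone put $\tau=(z^\epsilon-10)/\epsilon$, and write $z=Z(\tau)$ for the inverse relation. Put $\ell=z^{1-\epsilon}$. In the region
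\[
\mathcal W=\{(\tau,q-3)\in\Pi\}
\]
the derivative of $(\tau,q)\mapsto(z,\varrho)$ has positive determinant and singular values comparable to $\ell$. In $\mathcal W$ let $(t,y)=G^{-1}(\tau,q-3)$ and $\mathsf d=\mathsf d(t,y)$, and define
\[
v=Z(t)^\lambda,\qquad\Psi=\tfrac12(3+y\,\mathsf d^{\,a})^2,
\]
with $J$ given by~\eqref{eq:stream}. On $\partial\mathcal W$ these functions agree with $z^\lambda$ and $q^2/2$. We have $|t-\tau|\le1$ and $\partial_y\Psi\simeq|\nabla_{t,y}\Psi|\simeq\mathsf d^{\,a}$. Since $a=(p-2)(1-\gamma)$, Lemma~\ref{lem:snow} gives
\begin{equation}\label{eq:wall}
|\nabla v|\simeq z^{\lambda-1}\mathsf d^{1-\gamma},\qquad|J|\simeq z^{2\epsilon-2}\mathsf d^{(p-1)(1-\gamma)},
\end{equation}
and
\[
J\cdot\nabla v=\frac1\varrho\,\frac{\partial(v,\Psi)}{\partial(z,\varrho)}\simeq z^{(\lambda-1)p}\,\mathsf d^{p(1-\gamma)}.
\]
Thus~\eqref{eq:compat} holds in $\mathcal W$.

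Let $T=8^{1/\epsilon}$. Dilation by $T$ multiplies $q$ by $8$, so the sets $T^j\mathcal W$, $j\in\Z$, are disjoint. Extend the definition to them by $v(Tx)=T^\lambda v(x)$ and $J(Tx)=T^{2\epsilon-2}J(x)$. Do this in both cones, and put $(v,J)=(v_0,J_0)$ elsewhere. Then $v$ is locally Lipschitz in $\R^3_+$, $v\simeq v_0$, and~\eqref{eq:compat} holds. The field $J$ is divergence free off the two axes, because its stream function is locally Lipschitz there. It is locally bounded, so it is also divergence free across the axes.

Put $Y=(J\cdot\nabla v)^{(2-p)/p}J$, and define
\[
\mathsf M=\frac{Y\otimes Y}{Y\cdot\nabla v}+\frac{|\nabla v|}{(Y\cdot\nabla v)^{1/2}}\Bigl(\mathrm{Id}-\frac{\nabla v\otimes\nabla v}{|\nabla v|^2}\Bigr).
\]
By~\eqref{eq:compat}, $\mathsf M$ is bounded and uniformly positive definite. It has determinant $1$, and $\mathsf M\nabla v=Y$. For the operator~\eqref{eq:model} we get $\A(x,\nabla v)=J$. So $v$ is a positive solution in $\R^3_+$ that vanishes continuously on the boundary.

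\subsection{The second solution}
Let $0<\delta<1$. Choose a Lipschitz function $H$ of $x/|x|$ with $1\le H\le1+\delta$, such that $H=1$ on $\mathcal C_+$ and $H=1+\delta$ on $\mathcal C_-$. Let $u_R$ be the solution in $D=\R^3_+\cap B(0,R)$ with boundary values $vH$. By comparison, $v\le u_R\le(1+\delta)v$. Put
\[
w=u_R-v\ \text{ in }\mathcal C_+\cap D,\qquad w=(1+\delta)v-u_R\ \text{ in }\mathcal C_-\cap D,
\]
and $w=0$ in the rest of the two cones. Then $w$ is continuous and $0\le w\le\delta v$. In either cone let $z_0=Z(0)$, and consider the tubes
\[
\mathcal T_j=T^j\{q\le1,\ z\ge z_0\}=\{q\le8^j,\ z\ge T^jz_0\}.
\]

\begin{lem}\label{lem:tube}
There are $B\ge1$ and $\delta>0$, independent of $R$, such that $w\le B\delta\,T^{j\lambda/2}\sqrt v$ on $\mathcal T_j$ for every $j\in\Z$.
\end{lem}

\begin{proof}
For large $j$ the tube misses $D$, and there is nothing to prove. We use downward induction. By scaling, which only changes $R$, it suffices to deduce the case $j=0$ from the case $j=1$. The constants below are independent of $R$, $B$ and $\delta$.

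Let $\Sigma=\{q\le8,\ z\ge z_0\}$. On $\Sigma\cap\{z\le Tz_0\}$ we have $w\le\delta v\le C_2\delta$. Together with the case $j=1$, this shows that $W:=(w-C_2\delta)^+$ satisfies
\[
W=0\ \text{ on }\Sigma\cap\{z\le Tz_0\},\qquad W\le\delta_1z^{\lambda/2}\ \text{ on }\Sigma,
\]
where $\delta_1=CB\delta$. We will choose $\delta$ so that $\delta_1\le1$.

Write $g=|\nabla v|$. Subtract the two equations and test with $W\chi^p$, where $0\le\chi\le1$ is locally Lipschitz and vanishes near $\{q=8\}$. By~\eqref{eq:struct} and Young's inequality,
\begin{equation}\label{eq:cacc2}
\int_\Sigma g^{p-2}|\nabla W|^2\chi^p\lesssim\int_\Sigma\bigl(g^{p-2}W^2|\nabla\chi|^2+W^p|\nabla\chi|^p\bigr).
\end{equation}
The same estimate holds with $(W-k)^+$ in place of $W$, for any $k\ge0$.

We cut off inside the wall. Let $\mathsf h(t)=\delta_1Z(t)^{-\sigma}\le1$. Take $\chi=1$ for $q\le2$, $\chi=0$ for $q\ge4$, and $\chi=\min\{1,y^-/\mathsf h(t)\}$ in $\mathcal W$. Where $W\ne0$ in $\mathcal W$ we have $t>0$, so $\mathsf d=|y|$. On the set $\{-\mathsf h<y<0\}$, which carries $\nabla\chi$,
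\[
W|\nabla\chi|\lesssim\delta_1z^{\lambda/2}\,\frac{|y|^{1-\gamma}}{\ell\,\mathsf h}\simeq z^{\lambda-1}|y|^{1-\gamma}\simeq g
\]
by~\eqref{eq:wall}. The volume element is comparable to $\ell^3|y|^{2\gamma-2}\,dt\,dy\,d\vartheta$, and $\ell\,dt\simeq dZ$. Using~\eqref{eq:param}, we obtain from~\eqref{eq:cacc2} that
\begin{equation}\label{eq:leak}
\begin{aligned}
\int_{\Sigma\cap\{q\le2\}}g^{p-2}|\nabla W|^2&\lesssim\int_0^\infty Z^{(\lambda-1)p+3-3\epsilon}\int_0^{\mathsf h(t)}y^a\,dy\,dt\\
&\lesssim\delta_1^{1+a}\int_1^\infty Z^{\lambda-1-(1+a)\sigma}\,dZ\lesssim\delta_1^{1+a}.
\end{aligned}
\end{equation}

The layer $\{1/2<q<2\}$ meets no wall. In it $v=z^\lambda$, and $g^{p-2}\,dx\simeq z^{1-\lambda}\,dz\,dq\,d\vartheta$. Integrate $\nabla W$ along the curves on which $q$ and $\vartheta$ are constant, starting from $z=z_0$. The Cauchy--Schwarz inequality and~\eqref{eq:leak} give
\[
\int_{1/2}^2\int_0^{2\pi}W(z,q,\vartheta)^2\,d\vartheta\,dq\lesssim\delta_1^{1+a}z^\lambda\qquad\text{for }z\ge z_0.
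\]
Let $B'$ be a ball of radius $c\ell$ centered at a point of $\{q=1,\ z\ge Tz_0\}$, with $c$ so small that $B'$ lies in the layer. The mean of $W^2$ over $B'$ is then at most $C\delta_1^{1+a}z^\lambda$. In $B'$ we have $g\simeq z^{\lambda-1}$ and $W\lesssim g\ell$. So for cutoff functions $\chi$ supported in $B'$, estimate~\eqref{eq:cacc2} gives
\[
\int|\nabla(W-k)^+|^2\chi^p\lesssim\int\bigl((W-k)^+\bigr)^2\bigl(|\nabla\chi|^2+\ell^{p-2}|\nabla\chi|^p\bigr)\qquad\text{for }k\ge0.
\]
De Giorgi's iteration, with exponent $2$, therefore bounds $W^2$ at the center of $B'$ by a multiple of its mean over $B'$. We conclude that
\[
w\le C_2\delta+C_3(B\delta)^{(1+a)/2}\sqrt v\qquad\text{on }\partial\mathcal T_0 .
\]

On $\mathcal T_0$ we have $v\ge c$. Fix $B$ so large that $C_2\le\frac12B\sqrt v$ there. Since $a>1$, we can then fix $\delta$ so small that $C_3(B\delta)^{(1+a)/2}\le\frac12B\delta$. Thus $w\le B\delta\sqrt v$ on $\partial(\mathcal T_0\cap D)$.

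In $\mathcal C_+$, the function $v+B\delta\sqrt v$ is a concave increasing function of $v$, hence a supersolution. In $\mathcal C_-$, and for small $\delta$, the function $(1+\delta)v-B\delta\sqrt v$ is a convex increasing function of $v$ on $\mathcal T_0$, hence a subsolution. In both cases the comparison principle gives $w\le B\delta\sqrt v$ throughout $\mathcal T_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
A point on the axis of either cone lies in $\mathcal T_j$ for all sufficiently negative $j$. Letting $j\to-\infty$ in Lemma~\ref{lem:tube} shows that $w=0$ on both axes. As $R\to\infty$, a subsequence of $u_R$ converges locally uniformly to a solution $u$ in $\R^3_+$ with $v\le u\le(1+\delta)v$. It equals $v$ on the axis of $\mathcal C_+$ and $(1+\delta)v$ on the axis of $\mathcal C_-$.
\end{proof}

\section{The conformal Martin boundary}\label{sec:martin}

When $p=n$, a M\"obius change of variables turns~\eqref{eq:main} into an equation of the same kind with the same $\Lambda$. It also preserves the form~\eqref{eq:model} and the condition $\det\mathsf M=1$.

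\begin{proof}[Proof of Corollary~\ref{cor:C}]
(1) Let $u,v$ be kernel functions with pole $\xi$, and apply an inversion centered at $\xi$. The image $\Om'$ of $\Om$ is an unbounded uniform domain~\cite{MS}. Its complement is uniformly $n$-thick, because this property is equivalent to uniform perfectness, which is M\"obius invariant~\cite{JV}. The transformed functions vanish on all of $\partial\Om'$. Apply Theorem~\ref{thm:A} at a fixed point of $\partial\Om'$ and let $r\to\infty$. It follows that $u/v$ is constant.

Next let $y_j\to\xi$, and consider Green functions of $\Om$ with poles $y_j$, normalized at a fixed interior point. By Harnack's inequality and~\eqref{eq:growth}, every subsequence has a further subsequence that converges locally uniformly to a kernel function with pole $\xi$. Hence kernel functions exist, and by uniqueness the whole sequence converges. Kernel functions with different poles are distinct, by the maximum principle. The same compactness argument shows that the normalized kernel function depends continuously on its pole. This identifies the conformal Martin boundary with $\partial\Om$.

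(2) Transfer the operator and the two solutions of Theorem~\ref{thm:B}, with $p=n\ge5$, to the unit ball by a M\"obius map. The solutions become non-proportional kernel functions whose pole is the image of $\infty$.
\end{proof}

\end{document}
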